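\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Two-term Weyl law for the fractional Laplacian]{The Two-Term Weyl Law for the Fractional Laplacian on Lipschitz Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two-term asymptotics for the individual eigenvalues of the fractional Laplacian on any bounded Lipschitz domain whose periodic billiard trajectories have measure zero. For polyhedra this condition always holds. The main step shows that high-frequency states are reflected specularly, although the operator is non-local and the normal to the boundary is merely measurable. This also yields quantum ergodicity.
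\end{abstract}

\maketitle

\section{Introduction and main result}

\subsection{Introduction}

This paper is concerned with the high eigenvalues of the fractional Laplacian on a bounded open set $\Omega\subset\R^d$, $d\ge2$. For $0<s<1$ this operator is defined in $L^2(\Omega)$ by the form
\[
q(u)=\int_{\R^d}|p|^{2s}|\hat u(p)|^2\,dp=\frac12\iint J(x-y)|u(x)-u(y)|^2\,dx\,dy,
\]
where $J(z)$ is a constant multiple of $|z|^{-d-2s}$. The form domain consists of the $u\in H^s(\R^d)$ that vanish almost everywhere outside $\Omega$. The operator governs the isotropic $2s$-stable process killed outside $\Omega$, and it is not a power of the Dirichlet Laplacian. We denote its eigenvalues by $\lambda_1\le\lambda_2\le\dots$ and put $c_d=(2\pi)^{-d}|\{|p|<1\}|$. Our aim is the formula
\begin{equation}\label{eq:ev}
\lambda_j=\Big(\frac{j}{c_d|\Omega|}\Big)^{\frac{2s}d}+\frac{2s\,\kappa_{s,d}\,|\partial\Omega|}{d\,c_d|\Omega|}\Big(\frac{j}{c_d|\Omega|}\Big)^{\frac{2s-1}d}(1+o(1))\qquad\text{as }j\to\infty,
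\end{equation}
with a constant $\kappa_{s,d}>0$ that does not depend on $\Omega$.

The leading term is due to Blumenthal and Getoor \cite{BG}. The second term was first found in averages of the eigenvalues. Ba\~nuelos and Kulczycki \cite{BK} obtained it in the heat trace, and together with Siudeja \cite{BKS} they extended this to Lipschitz domains. Frank and Geisinger \cite{FG} obtained it in the sum of the first $j$ eigenvalues when $\partial\Omega\in C^{1,\alpha}$. The question whether it survives without any averaging, as in Ivrii's theorem for the Laplacian \cite{I80}, was raised in \cite{BKS} and repeated in \cite{FG}. Ivrii \cite{I16} later obtained \eqref{eq:ev} for $C^\infty$ boundaries, under his usual assumption that periodic billiard trajectories have measure zero.

Here we answer the question, under the same dynamical assumption, for all Lipschitz domains. This is the class of \cite{BKS}. It contains the domains of \cite{FG}, all convex domains and all Lipschitz polyhedra. For comparison, two-term asymptotics for the ordinary Laplacian on Lipschitz domains were proved by Frank and Larson \cite{FL} for Riesz means of positive order. For the counting function of the Laplacian, Bronstein and Ivrii \cite{BI,I03} require a $C^1$-Dini boundary. We do not remove the dynamical assumption, a problem which is listed as open in \cite{Zh}, and we obtain no rate in \eqref{eq:ev}.

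The method of \cite{I16} rests on propagation of singularities and successive approximations at a smooth boundary. Neither is available in our setting. There is no curvature, the billiard flow is only a measurable map, and waves do not have finite speed. We construct no parametrix at the boundary. We use instead that the form domain is preserved by translations into $\Omega$, and that translations along the tangent plane are, at almost every point, nearly of this kind.

\subsection{Main result}

From now on $\Omega$ has Lipschitz boundary, with surface measure $\sigma$ and inner unit normal $\nu$. We equip
\[
\Sigma_\pm=\{(x,\omega)\in\partial\Omega\times\Sph:\ \pm\,\omega\cdot\nu(x)>0\}
\]
with the finite measure $|\omega\cdot\nu|\,d\sigma\,d\omega$. By the area formula, almost every line meets $\partial\Omega$ in finitely many points and crosses it transversally at each of them. Hence, up to a null set, $\Omega\times\Sph$ is a disjoint union of chords running from $\Sigma_+$ to $\Sigma_-$. Moreover $dx\,d\omega=|\omega\cdot\nu|\,d\sigma\,d\omega\,dt$, where $t$ is arc length on the chord. If $L(x,\omega)$ is the length of the chord through $(x,\omega)$, we obtain Santal\'o's formula
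\begin{equation}\label{eq:santalo}
\int_{\Omega\times\Sph}\frac{dx\,d\omega}{L(x,\omega)}=\int_{\Sigma_+}|\omega\cdot\nu|\,d\sigma\,d\omega<\infty .
\end{equation}
Following a chord and then reflecting is a measure preserving map of $\Sigma_+$. By Poincar\'e recurrence, the chord lengths along almost every orbit have an infinite sum. The billiard flow $\Phi_t$ is therefore defined for all times at almost every point of $\Omega\times\Sph$, and it preserves $dx\,d\omega$. We call $\Omega$ \emph{non-periodic} if the periodic points of this flow form a null set.

According to \cite[Theorem 1]{FG} there is a constant $L^{(2)}_{s,d}>0$ such that, for $C^{1,\alpha}$ domains,
\begin{equation}\label{eq:FG}
\sum_j(\Lambda-\lambda_j)_+=\tfrac{2s}{d+2s}\,c_d|\Omega|\Lambda^{1+\frac d{2s}}-L^{(2)}_{s,d}|\partial\Omega|\Lambda^{1+\frac{d-1}{2s}}(1+o(1)) .
\end{equation}
We put $\kappa_{s,d}=\frac{d-1+2s}{2s}L^{(2)}_{s,d}$ and $N(\Lambda)=\#\{j:\lambda_j<\Lambda\}$.

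\begin{theorem}\label{thm:main}
Let $0<s<1$ and $d\ge2$, and let $\Omega\subset\R^d$ be a bounded, non-periodic open set with Lipschitz boundary. Then
\begin{equation}\label{eq:main}
N(\Lambda)=c_d|\Omega|\,\Lambda^{\frac d{2s}}-\kappa_{s,d}|\partial\Omega|\,\Lambda^{\frac{d-1}{2s}}+o\big(\Lambda^{\frac{d-1}{2s}}\big)\qquad\text{as }\Lambda\to\infty .
\end{equation}
Equivalently, \eqref{eq:ev} holds. In particular, both formulas hold for every polyhedron with Lipschitz boundary.
\end{theorem}

The proof also gives a version of the quantum ergodicity theorem, which for the Laplacian with boundary is due to G\'erard and Leichtnam \cite{GL} and to Zelditch and Zworski \cite{ZZ}.

\begin{theorem}\label{thm:qe}
Let $\Omega$ be a bounded Lipschitz domain with ergodic billiard flow, and let $(u_j)$ be orthonormal eigenfunctions corresponding to $(\lambda_j)$. Let $a\in C(\overline\Omega)$ and $b\in C_c(\R^d)$, and let $\langle ab\rangle$ be the mean of $a(x)b(\omega)$ over $\Omega\times\Sph$. Then
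\[
\lim_{R\to\infty}R^{1-d}\sum_{R\le\lambda_j^{1/2s}<R+1}\big|(u_j,a\,b(-i\nabla/R)u_j)-\langle ab\rangle\big|=0 .
\]
\end{theorem}

\subsection{Strategy of the proof}

We dilate the domain by a large factor $R$. Let $H$ be the fractional Laplacian on $\Omega_R=R\Omega$, let $\HH$ be its form domain, and let $H_0=(-\Delta)^s$ in $L^2(\R^d)$. The eigenvalues of $H$ are $R^{-2s}\lambda_j$. We write $e(x,\lambda)$ for the diagonal of the kernel of $\one(H<\lambda)$, and we consider energies in $I=[(3/4)^{2s},(3/2)^{2s}]$.

As in \cite{FG}, we localize on a scale that depends on the distance to the boundary. By \cite[Theorem 1.4.10]{Ho} there are real functions $\varphi_i$ with $\sum_i\varphi_i^2=1$ on $\R^d$, supported in balls $B_i=B(x_i,w_i)$ of bounded overlap, such that
\begin{equation}\label{eq:part}
C^{-1}\le\frac{w_i}{(1+r_i)^{3/4}}\le C,\qquad r_i=\dist(x_i,\Omega_R^c),\qquad|\partial^\alpha\varphi_i|\le C_\alpha w_i^{-|\alpha|}.
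\end{equation}
Our estimates depend on the partition only through these constants and the overlap. The local errors in Weyl's law are
\[
\E_i(\lambda)=\int_{\Omega_R}\varphi_i(x)^2\big(e(x,\lambda)-c_d\lambda_+^{d/2s}\big)\,dx .
\]
We treat three zones separately. Within a bounded distance of the boundary we compute nothing and only show that the local error is continuous in the energy.

\begin{proposition}\label{pro:cluster}
For large $R$, all $x\in\Omega_R$ and all $\lambda,\lambda'\in I$,
\[
|e(x,\lambda)-e(x,\lambda')|\le C\big(|\lambda-\lambda'|+R^{-1}\big).
\]
\end{proposition}

In the intermediate zone we use Seeley's idea \cite{Se} that a ray need only be free in one direction of time. The sum over all scales then converges because of \eqref{eq:santalo}.

\begin{proposition}\label{pro:mid}
There is a function $\epsilon(\delta)$, tending to $0$ as $\delta\to0$, such that for large $K$, small $\delta$ and all $\lambda\in I$,
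\[
\sum_{K\le r_i<\delta R}|\E_i(\lambda)|\le C\big(K^{-1/4}+\epsilon(\delta)\big)R^{d-1}.
\]
\end{proposition}

The dynamical assumption is needed only in the bulk.

\begin{proposition}\label{pro:bulk}
If $\Omega$ is non-periodic and $\delta>0$, then $\sum_{r_i\ge\delta R}\E_i(\lambda)=o(R^{d-1})$ as $R\to\infty$, uniformly in $\lambda\in I$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $E(R)=R^{1-d}(N(R^{2s})-c_d|\Omega|R^d)$. For $3/4\le\theta\le3/2$ we have
\[
\theta^{d-1}E(\theta R)=R^{1-d}\sum_i\E_i(\theta^{2s}).
\]
The balls with $r_i<K$ cover a part of $\Omega_R$ of volume at most $CKR^{d-1}$, and $e(x,\lambda)$ is bounded by \eqref{eq:heat} below. The three propositions therefore show that $E$ is bounded on $(0,\infty)$ and that
\[
\limsup_{R\to\infty}\ \sup_{|\theta-1|\le\eta}|E(\theta R)-E(R)|\le CK\eta+CK^{-1/4}+C\epsilon(\delta).
\]
Letting $\eta\to0$, and then $K\to\infty$ and $\delta\to0$, we see that $E$ is slowly oscillating as a function of $\ln R$.

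Put $\beta=(d-1)/2s$. The main theorem of \cite{BKS} states that for bounded Lipschitz domains, as $t\to0$,
\[
\sum_je^{-t\lambda_j}=\Gamma(1+\tfrac d{2s})\,c_d|\Omega|\,t^{-d/2s}-C_2|\partial\Omega|\,t^{-\beta}+o(t^{-\beta}),
\]
where $C_2$ depends only on $s$ and $d$. The Laplace transform of \eqref{eq:FG} for a ball shows that $C_2=\Gamma(1+\beta)\kappa_{s,d}$. Hence
\[
\int_0^\infty(t\Lambda)^{1+\beta}e^{-t\Lambda}E(\Lambda^{1/2s})\,\frac{d\Lambda}\Lambda\longrightarrow-\Gamma(1+\beta)\,\kappa_{s,d}|\partial\Omega|\qquad\text{as }t\to0 .
\]
This is a multiplicative convolution. The Mellin transform of its kernel is $\Gamma(1+\beta+i\tau)$, which has no real zeros $\tau$. The Wiener--Pitt theorem for bounded, slowly oscillating functions \cite[Theorem 9.7]{Ru} gives $E(R)\to-\kappa_{s,d}|\partial\Omega|$. This is \eqref{eq:main}, and \eqref{eq:ev} follows by inversion. Polyhedra are treated in Section \ref{sec:disc}.
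\end{proof}

Propositions \ref{pro:cluster} and \ref{pro:mid} are proved in Sections \ref{sec:cluster} and \ref{sec:mid}. Section \ref{sec:refl} contains the law of reflection and the proof of Theorem \ref{thm:qe}. Proposition \ref{pro:bulk} is proved in Section \ref{sec:bulk}.

\subsection*{Notation}
Functions on $\Omega_R$ are extended by zero. We write $D=-i\nabla$, $\tau_yu=u(\cdot-y)$, $\langle x\rangle=(1+|x|^2)^{1/2}$ and
\[
A=\frac R{2s}(H-1).
\]
The norm $\|\cdot\|$ is that of $L^2$. The parameter $R$ is always large, and constants do not depend on it.

\section{Spectral clusters up to the boundary}\label{sec:cluster}

\subsection{Preliminaries}

The heat kernel of $H$ lies between $0$ and that of $H_0$. Consequently,
\begin{equation}\label{eq:heat}
0\le e^{-H}(x,y)\le C\langle x-y\rangle^{-d-2s},\qquad e(x,\lambda)\le C\lambda^{d/2s}.
\end{equation}
We shall use the elementary bounds
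\begin{equation}\label{eq:elem}
\big||p+\eta|^{2s}-|p|^{2s}\big|\le C\begin{cases}\min\{|\eta|^{2s},|\eta||p|^{2s-1}\}&\text{if }s\le1/2,\\ |\eta|(|p|+|\eta|)^{2s-1}&\text{if }s>1/2.\end{cases}
\end{equation}
Let $\chi\in C_c^\infty(\R^d)$ be real. By \eqref{eq:elem}, $[H_0,\chi]$ is bounded from $H^s$ to $L^2$. If $s\le1/2$, it is also bounded in $H^b$ for $0\le b\le1/2$. In both cases the norm is at most $C\int\langle\eta\rangle^2|\hat\chi|\,d\eta$. For $u$ in the domain of $H$ we have the localization formula
\begin{equation}\label{eq:ims}
q(\chi u)=\re(\chi^2u,Hu)+\frac12\re\iint J(x-y)(\chi(x)-\chi(y))^2\,\overline{u(x)}u(y)\,dx\,dy .
\end{equation}
Put $F=\chi Hu+[H_0,\chi]u$. Then $q(\chi u,v)=(F,v)$ for all $v\in\HH$. Since $q$ is translation invariant, it follows that
\begin{equation}\label{eq:shift}
q\big((\tau_y-1)\chi u\big)=-2\re\big(F,(\tau_y-1)\chi u\big)\qquad\text{whenever }\tau_y\chi u\in\HH .
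\end{equation}
This is Savar\'e's device \cite{Sa}, which was applied to the fractional Laplacian in \cite{BN}.

\begin{lemma}\label{lem:reg}
If $u\in\ran\one(H\le2)$, then $\|u\|_{H^{1/2}}\le C\|u\|$.
\end{lemma}

\begin{proof}
The bound holds with $H^s$ in place of $H^{1/2}$, so we may assume $s<1/2$. Suppose that it holds in $H^b$ for some $b<1/2$, and let $\|u\|=1$. We use a fixed finite partition of unity on $\overline\Omega$, dilated by $R$. It can be chosen so that for each of its members $\chi$ there is an open cone $\mathcal C$ with $\tau_y\chi u\in\HH$ for $y\in\mathcal C$, $|y|\le1$.

The hypothesis applies to $u$ and to $Hu$, so $\|F\|_{H^b}\le C$. The right side of \eqref{eq:shift} is then at most $C|y|^{2b}$. Averaging over $y\in\mathcal C$ with $|y|\le\delta$ gives
\[
\int_{|p|\ge1/\delta}|p|^{2s}|\widehat{\chi u}|^2\,dp\le C\delta^{2b},\qquad0<\delta\le1 .
\]
Thus the bound holds in $H^{b'}$ for every $b'<b+s$. Finitely many steps prove the lemma.
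\end{proof}

\subsection{A virial inequality}

We use a Morawetz multiplier and Morrey norms, in the spirit of \cite{PV}. Commutators are computed through the resolvent representation of $H_0$, as in \cite{BHL}. For $\beta>0$ let $G_\beta=(\beta-\Delta)^{-1}$ and $u_\beta=G_\beta u$. With $b_s=\pi^{-1}\sin\pi s$ we have
\begin{equation}\label{eq:bala}
H_0=b_s\int_0^\infty\beta^{s-1}(1-\beta G_\beta)\,d\beta,\qquad s\,q(u)=b_s\int_0^\infty\beta^s\|\nabla u_\beta\|^2\,d\beta .
\end{equation}
For a smooth vector field $X$ with Jacobian matrix $X'$ we define
\begin{align*}
\mathcal T_X(u)&=\frac{b_s}2\int_0^\infty\beta^s\int\nabla\dv X\cdot\nabla|u_\beta|^2\,dx\,d\beta,\\
\mathcal M_X(u)&=2b_s\re\int_0^\infty\beta^s\int\overline{\nabla u_\beta}\cdot X'\nabla u_\beta\,dx\,d\beta+\mathcal T_X(u).
\end{align*}
Finally, for $\rho\ge1$ let
\[
S_\rho(u)=\sup_{x\in\R^d,\ r\ge\rho}r^{-1}\|u\|^2_{L^2(B(x,r))}\le\rho^{-1}\|u\|^2 .
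\]

\begin{lemma}\label{lem:T}
Let $\rho\ge1$ and assume that
\begin{equation}\label{eq:X}
|\partial^\alpha X(x)|\le C_\alpha(\rho+|x-x_0|)^{-|\alpha|}\qquad\text{for all }\alpha .
\end{equation}
Then $|\mathcal T_X(u)|\le C\rho^{-2s}S_\rho(u)$.
\end{lemma}

\begin{proof}
Put $S=S_\rho(u)$, $\ell=\beta^{-1/2}$ and $k_\ell(z)=|z|^{1-d}e^{-|z|/2\ell}$. The kernel of $G_\beta$ satisfies $|G_\beta|\le C\ell k_\ell$ and $|\nabla G_\beta|\le Ck_\ell$. We claim that for every ball $B$ of radius $r\ge\rho$,
\begin{equation}\label{eq:conv}
\big\|k_\ell*|u|\big\|^2_{L^2(B)}\le CS\,r\,\ell\min\{r,\ell\}.
\end{equation}
For $\ell\le r$ this is Minkowski's inequality, since $\|k_\ell\|_{L^1}=C\ell$. Let $\ell>r$. The part $|z|\le r$ of the kernel contributes at most $Cr(Sr)^{1/2}$ to the norm, for the same reason. By the Schwarz inequality, a dyadic shell $t\le|z|\le2t$ with $t\ge r$ contributes at most
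\[
Cr^{d/2}t^{1-d/2}(St)^{1/2}e^{-t/2\ell}\le Cr(St)^{1/2}e^{-t/2\ell}.
\]
Summing over $t$ proves \eqref{eq:conv}.

We now split the $x$-integral in $\mathcal T_X$ into dyadic shells around $x_0$ of radii $r\ge\rho$. If $\ell\ge\rho$, it is bounded by
\[
C\sum_rr^{-2}\,S\,r\,\ell^2\min\{r,\ell\}\le CS\ell^2\big(1+\ln(\ell/\rho)\big).
\]
If $\ell\le\rho$, we first integrate by parts and obtain the bound $C\sum_rr^{-3}Sr\ell^4\le CS\ell^4\rho^{-2}$. Integration against $\beta^s\,d\beta$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:virial}
Let $X$ be the sum of two fields, each satisfying \eqref{eq:X} with some $\rho\ge1$ and $x_0$. Assume that $X\cdot\nu\ge0$ almost everywhere on $\partial\Omega_R$. Then
\[
\mathcal M_X(u)\le CR^{-1}\|u\|^2\qquad\text{for }u\in\ran\one(|H-1|\le R^{-1}).
\]
\end{lemma}

\begin{proof}
Let $\mathcal L=X\cdot\nabla+\frac12\dv X$. The unitary group $V_t=e^{-t\mathcal L}$ transports functions along the flow of $X$, and it is strongly continuous in every Sobolev space. For a Schwartz function $v$, \eqref{eq:bala} and the antisymmetry of $\mathcal L$ give
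\[
2\re q(v,\mathcal Lv)=2b_s\int_0^\infty\beta^s\re(\mathcal Lv_\beta,-\Delta v_\beta)\,d\beta=\mathcal M_X(v).
\]
By \eqref{eq:bala} and Lemma \ref{lem:T}, the form $\mathcal M_X$ is bounded on $H^s$. Hence the identity $\frac d{dt}q(V_tv)=-\mathcal M_X(V_tv)$ extends to all $v\in H^s$.

The distribution $X\cdot\nabla\one_{\Omega_R}$ is non-negative. So for $t\ge0$ the flow maps $\Omega_R$ into itself up to null sets, and $z_t=V_tu-u\in\HH$. Using $\|V_tu\|=\|u\|$ we find
\[
q(V_tu)-q(u)=2\re((H-1)u,z_t)+q(z_t)-\|z_t\|^2 .
\]
By Lemma \ref{lem:reg}, $u\in H^{1/2}$. Therefore $z_t/t\to-\mathcal Lu$ in $H^{-1/2}$ and, by interpolation and density, $\|z_t\|^2=o(t)$. We drop $q(z_t)\ge0$, divide by $t$ and let $t\to0+$. This gives
\[
\mathcal M_X(u)\le2\re((H-1)u,\mathcal Lu)\le C\|(H-1)u\|_{H^{1/2}}\|u\|_{H^{1/2}} .
\]
It remains to apply Lemma \ref{lem:reg} to both factors.
\end{proof}

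\subsection{Proof of Proposition \ref{pro:cluster}}

Let $u\in\ran\one(|H-1|\le R^{-1})$ be normalized, and let $\rho\ge1$ and $x_0\in\R^d$. Since $\partial\Omega$ is Lipschitz, there is a field $Y\in C_c^\infty(\R^d,\R^d)$ with $Y\cdot\nu\ge1$ almost everywhere on $\partial\Omega$. We apply Lemma \ref{lem:virial} to $X=X_1+X_2$, where
\[
X_1(x)=\frac{x-x_0}{(\rho^2+|x-x_0|^2)^{1/2}},\qquad X_2(x)=Y(x/R).
\]
The field $X_2$ satisfies \eqref{eq:X} at scale $R$, so $|\mathcal M_{X_2}(u)|\le C/R$. The matrix $X_1'$ is positive everywhere, and it is at least $c/\rho$ on $B=B(x_0,2\rho)$. Let $0\le\chi\le1$ be supported in $B$ and equal to $1$ on $B(x_0,\rho)$, with $|\nabla\chi|\le C/\rho$. With $S=S_\rho(u)$, Lemmas \ref{lem:T} and \ref{lem:virial} give
\begin{equation}\label{eq:mor}
\int_0^\infty\beta^s\|\chi\nabla u_\beta\|^2\,d\beta\le C\rho R^{-1}+C\rho^{1-2s}S .
\end{equation}

We compare the left side with the expression for $q(\chi u)$ in \eqref{eq:bala}. For $\beta\le\rho^{-2}$ we simply use $\|\nabla G_\beta\chi u\|^2\le C\beta^{-1}\rho S$. For $\beta\ge\rho^{-2}$ we use that the kernel of $[\nabla G_\beta,\chi]$ is bounded by
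\[
C\rho^{-1}|x-y|\,k_\ell(x-y)\big(\one_B(x)+\one_B(y)\big).
\]
By the inequalities of Minkowski and Young, $\|[\nabla G_\beta,\chi]u\|^2\le C\beta^{-2}\rho^{-1}S$. Both errors integrate to $C\rho^{1-2s}S$. Hence $q(\chi u)$ also obeys the bound in \eqref{eq:mor}.

Since $\int J(z)\min\{1,|z|^2/\rho^2\}\,dz=C\rho^{-2s}$, Minkowski's inequality bounds the double integral in \eqref{eq:ims} by $C\rho^{1-2s}S$. Moreover, $\re(\chi^2u,Hu)\ge\|\chi u\|^2-R^{-1}$. Altogether,
\[
\rho^{-1}\|u\|^2_{L^2(B(x_0,\rho))}\le CR^{-1}+C\rho^{-2s}S_\rho(u).
\]
We take the supremum over $x_0$ and $\rho\ge\rho_0$. If $\rho_0$ is a large enough constant, the last term can be absorbed, and we obtain $S_{\rho_0}(u)\le C/R$.

The same bound applies to $e^Hu$. Writing $u=e^{-H}e^Hu$ and using \eqref{eq:heat}, we get $|u(x)|^2\le C/R$. Taking the supremum over $u$, we see that the kernel of $\one(|H-1|\le R^{-1})$ is at most $C/R$ on the diagonal. A dilation moves any $\lambda\in I$ to $1$, and the proposition follows. \qed

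\medskip

Combining the proposition with \eqref{eq:heat} we obtain, for a sufficiently large fixed $n$,
\begin{equation}\label{eq:G}
|G|(A)(x,x)\le CR^{-1}\sup_\zeta\,\langle\zeta\rangle^n|G(\zeta)| .
\end{equation}
If $G$ decays rapidly and $\epsilon>0$, then by \eqref{eq:heat} the trace of $|G|(A)\one(|H-1|>\epsilon)$ is $O(R^{-\infty})$.

\subsection{Local energy bounds}

Fix $M>0$ and let $(u_j)$ be an orthonormal basis of $\ran\one(|A|\le M)$ consisting of eigenfunctions. The distributions
\[
f_j=H_0u_j-Hu_j\in H^{-s}(\R^d)
\]
annihilate $\HH$. They play the role of the normal derivatives in the local theory.

\begin{lemma}\label{lem:local}
Let $\chi$ be real and supported in a ball, with the radius and the derivatives of $\chi$ bounded by fixed constants. Then $\sum_j\|\chi f_j\|^2_{H^{-s}}\le C/R$. If $|y|\le C$ and $\tau_y\chi u_j\in\HH$ for all $j$, then
\[
\sum_j\|(\tau_y-1)\chi u_j\|^2_{H^s}\le C|y|^s/R .
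\]
\end{lemma}

\begin{proof}
By \eqref{eq:G} we have $\sum_j|u_j(x)||u_j(x')|\le C/R$, so \eqref{eq:ims} gives $\sum_j\|\chi u_j\|_{H^s}^2\le C/R$. Let $\tilde\chi$ be a similar cutoff that equals $1$ within distance $1$ of $\supp\chi$. Then
\[
F_j:=\chi Hu_j+[H_0,\chi]u_j=\chi Hu_j+[H_0,\chi]\tilde\chi u_j-\chi H_0(1-\tilde\chi)u_j .
\]
The last term is pointwise at most $C|\chi|\,(\langle\cdot\rangle^{-d-2s}*|u_j|)$. Therefore $\sum_j\|F_j\|^2\le C/R$. The first claim follows from $\chi f_j=H_0\chi u_j-F_j$. The second follows from \eqref{eq:shift} and $\|(\tau_y-1)v\|\le C|y|^s\|v\|_{H^s}$.
\end{proof}

\section{Local asymptotics in the intermediate zone}\label{sec:mid}

In this section $\varphi=\varphi_i$, $w=w_i$ and $\E=\E_i$, where $r_i$ is so large that $w\ge1$ and $\overline{B_i}\subset\Omega_R$. The functions $\psi_p=e^{ip\cdot x}\varphi$ belong to the domain of $H$, and $H\psi_p=\one_{\Omega_R}H_0\psi_p$. By Plancherel's theorem,
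\begin{equation}\label{eq:planch}
\E(\lambda)=\int\Big(\|\one(H<\lambda)\psi_p\|^2-\|\one(H_0<\lambda)\psi_p\|^2\Big)\frac{dp}{(2\pi)^d}.
\end{equation}
For $p\ne0$, $n\ge2$ and all $\eta$ we have
\[
|p+\eta|^{2s}=\sum_{|\alpha|<n}c_\alpha(p)\eta^\alpha+O(|p|^{2s-n}|\eta|^n),\qquad|c_\alpha(p)|\le C|p|^{2s-|\alpha|}.
\]
Hence
\begin{equation}\label{eq:taylor}
\Big\|H_0\psi_p-e^{ip\cdot x}\sum_{|\alpha|<n}c_\alpha(p)D^\alpha\varphi\Big\|\le C_n|p|^{2s}(w|p|)^{-n}w^{d/2}.
\end{equation}

\subsection{Wave packets}

\begin{lemma}\label{lem:off}
For $\epsilon>0$ and any Borel set $U\subset\R$,
\begin{align*}
\int_{|p|\le2,\ \dist(|p|^{2s},U)\ge\epsilon}\|\one_U(H)\psi_p\|^2\,dp&\le C\epsilon^{-2}w^{d-2},\\
\int_{|p|\ge2}\|\one(H\le(3/2)^{2s})\psi_p\|^2\,dp&\le Cw^{d-2}.
\end{align*}
The same bounds hold for $H_0$.
\end{lemma}

\begin{proof}
For $|p|\le2$, \eqref{eq:elem} gives $\|(H-|p|^{2s})\psi_p\|\le C(1+|p|^{2s-1})w^{d/2-1}$. The square of the right side is locally integrable in $p$ because $d\ge2$. This proves the first bound.

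Let $P$ be the projection in the second bound and let $|p|\ge2$. By \eqref{eq:taylor},
\[
\|P\psi_p\|\le C|p|^{-2s}\|P(H-|p|^{2s})\psi_p\|\le C\sum_{1\le|\alpha|<n}|p|^{-|\alpha|}\|Pe^{ip\cdot x}D^\alpha\varphi\|+C(w|p|)^{-n}w^{d/2}.
\]
The functions $w^{|\alpha|}D^\alpha\varphi$ satisfy the same kind of bounds as $\varphi$. Iterating $n$ times, we get $\|P\psi_p\|\le C(w|p|)^{-n}w^{d/2}$. We take $n>d/2$ and integrate.
\end{proof}

\begin{lemma}\label{lem:packet}
Let $1/2\le|p|\le2$, $v=2s|p|^{2s-2}p$ and $|t|\le w^{5/3}$. Assume that $\supp\varphi+t'v\subset\Omega_R$ for all $t'$ between $0$ and $t$. Then for every $k$ there is a function $\varphi_t$, supported in $\supp\varphi$ and with $|\partial^\alpha\varphi_t|\le C_{\alpha,k}w^{-|\alpha|}$, such that both $e^{-itH}\psi_p$ and $e^{-itH_0}\psi_p$ differ from
\[
\Psi_t(x)=e^{ip\cdot x-it|p|^{2s}}\varphi_t(x-tv)
\]
by at most $C_k|t|w^{-k}$ in $L^2$.
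\end{lemma}

\begin{proof}
Let $Q=\sum_{2\le|\alpha|<n}c_\alpha(p)D^\alpha$ and $\varphi_t=\sum_{j<n}(-itQ)^j\varphi/j!$. Each factor $tQ$ gains $|t|w^{-2}\le w^{-1/3}$. By \eqref{eq:taylor}, applied to $\varphi_t$, we have $\|(i\partial_t-H_0)\Psi_t\|\le Cw^{-k}$ if $n$ is large. Since $\Psi_t\in C_c^\infty(\Omega_R)$, the same bound holds with $H$ in place of $H_0$. Duhamel's formula completes the proof.
\end{proof}

For $\omega\in\Sph$ we define a measure on $\R$ by
\[
\mu_\omega(U)=\int_{1/2}^2\|\one_U(H)\psi_{\xi\omega}\|^2\,\xi^{d-1}\,d\xi .
\]
Let $\mu^0_\omega$ be the same measure for $H_0$, and let $\Xi_\omega(\lambda)=(\mu_\omega-\mu^0_\omega)((-\infty,\lambda))$. By \eqref{eq:planch} and Lemma \ref{lem:off},
\begin{equation}\label{eq:EXi}
\E(\lambda)=(2\pi)^{-d}\int_{\Sph}\Xi_\omega(\lambda)\,d\omega+O(w^{d-2}),\qquad\lambda\in I .
\end{equation}
We say that $T\in(0,w^{5/3}]$ is \emph{free} for $\omega$ if at least one of the two tubes $\supp\varphi\pm[0,T]\,\omega$ is contained in $\Omega_R$.

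\begin{lemma}\label{lem:esseen}
Up to an error of total variation $O(w^{-\infty})$, the measure $\mu^0_\omega$ has a density bounded by $Cw^d$. If $T$ is free for $\omega$, then for every $k$,
\begin{equation}\label{eq:FT}
\Big|\int e^{-it\lambda}\,d\Xi_\omega(\lambda)\Big|\le C_k|t|w^{-k}\qquad\text{for }|t|\le T/4,
\end{equation}
and $\sup_\lambda|\Xi_\omega(\lambda)|\le Cw^d/T$.
\end{lemma}

\begin{proof}
The measure $\mu^0_\omega$ is the image of $|\hat\varphi(\eta)|^2\xi^{d-1}\,d\eta\,d\xi$ under $(\eta,\xi)\mapsto|\xi\omega+\eta|^{2s}$. For $|\eta|\le1/4$ the $\xi$-derivative of this map is bounded below. For $|\eta|>1/4$ we replace $\eta$ by $0$ in the map. The result is a measure of the same mass with density at most $Cw^d$. It differs from $\mu^0_\omega$ by $O(w^{-\infty})$ in total variation, and their Fourier transforms differ by $|t|\,O(w^{-\infty})$.

Since $|v|\le4$, Lemma \ref{lem:packet} gives \eqref{eq:FT} for one sign of $t$. The other sign follows by complex conjugation.

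Finally we use Esseen's inequality \cite[Section XVI.3]{Fe}. If two positive measures have the same finite mass and the second has density at most $m$, then their distribution functions differ by at most
\[
C\int_{-T'}^{T'}|\hat\mu_1(t)-\hat\mu_2(t)|\,\frac{dt}{|t|}+\frac{Cm}{T'}
\]
for every $T'>0$. With $T'=T/4$ this proves the last claim.
\end{proof}

\subsection{Proof of Proposition \ref{pro:mid}}

By the uniform cone property there are $\rho_0,C_0>0$ such that for every $x_0\in\partial\Omega_R$ there is a unit vector $\mathbf e$ with
\[
B(x+C_0\tau\mathbf e,\tau)\subset\Omega_R\qquad\text{for }x\in\Omega_R\cap B(x_0,3\rho_0R),\quad0<\tau<\rho_0R .
\]
Let $K\le r_i<\delta R$. We take for $x_0$ a boundary point nearest to $x_i$ and put $B_i^-=B_i-3C_0w_i\mathbf e$. If $K$ is large, then $w_i$ is much smaller than $r_i$. The balls $B_i^-$ then have bounded overlap, and their points have distance between $r_i/2$ and $2r_i$ from $\Omega_R^c$.

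Let $x\in B_i^-$, so that $B_i\subset B(x+3C_0w_i\mathbf e,3w_i)$. If a segment of length at most $\rho_0R$ starts at $x$ and lies in $\Omega_R$, then the cone property shows that the parallel tube starting at $B_i$ lies in $\Omega_R$. The chord of $\Omega_R$ through $(x,\omega)$ has length $RL(x/R,\omega)$, and $x$ cuts it into two parts. Considering the longer part, we see that
\[
\min\big\{w_i^{5/3},\ \rho_0R,\ \tfrac13RL(x/R,\omega)\big\}
\]
is free for $\omega$. We insert this into Lemma \ref{lem:esseen} and average over $x\in B_i^-$. With \eqref{eq:EXi} we obtain
\[
|\E_i(\lambda)|\le C\int_{B_i^-}\int_{\Sph}\Big(\dist(x,\Omega_R^c)^{-5/4}+\frac1R+\frac1{RL(x/R,\omega)}\Big)d\omega\,dx .
\]
The points of $\Omega_R$ within distance $r$ of the boundary have volume at most $CrR^{d-1}$. Summing over $i$ therefore gives the claim with
\[
\epsilon(\delta)=\delta+\int_{\{x\in\Omega:\ \dist(x,\partial\Omega)\le2\delta\}}\int_{\Sph}\frac{d\omega\,dx}{L(x,\omega)} .
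\]
This tends to zero by \eqref{eq:santalo}. \qed

\section{Reflection at the boundary}\label{sec:refl}

\subsection{Semiclassical measures}

Fix a real Schwartz function $g$. Along a sequence $R\to\infty$ we consider operators $\gamma$ in $L^2(\Omega_R)$ with
\[
0\le\gamma\le g(A)^2,
\]
and we put $\gamma_t=e^{-itA}\gamma e^{itA}$. By \eqref{eq:G} we have $\gamma_t(x,x)\le C/R$, and the trace norms of $(1+H)\gamma$ and $[A,\gamma]$ are $O(R^{d-1})$. The standard construction \cite[Chapter 5]{Zw} therefore gives, along a subsequence, finite positive measures $m_t$ on $\R^d\times\R^d$ with
\begin{equation}\label{eq:wigner}
R^{1-d}\tr\big(a(\cdot/R)\,b(D)\gamma_t\big)\longrightarrow\int a(x)b(p)\,dm_t\qquad\text{for all }t .
\end{equation}
Here $a$ is bounded and continuous, and $b$ is continuous and $o(|p|^s)$ at infinity. The map $t\mapsto m_t$ is Lipschitz in total variation.

Let $\psi_{i,p}=e^{ip\cdot x}\varphi_i$. The measure $m_t$ is also the weak limit of
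\begin{equation}\label{eq:husimi}
R^{1-d}\sum_i\delta_{x_i/R}\otimes(\psi_{i,p},\gamma_t\psi_{i,p})\,\frac{dp}{(2\pi)^d}.
\end{equation}
Indeed, for smooth $a$ the integral of $a(x)e^{-iy\cdot p}$ against \eqref{eq:husimi} equals $R^{1-d}\sum_ia(x_i/R)\tr(\varphi_i\tau_y\varphi_i\gamma_t)$, and
\[
\sum_ia(x_i/R)\varphi_i(x)\varphi_i(x-y)=a(x/R)+O\big(R^{-1/4}+(1+\dist(x,\Omega_R^c))^{-3/4}\big).
\]
The error is negligible because the kernel of $\gamma_t$ is $O(R^{-1})$. The claim now follows from \eqref{eq:wigner} and L\'evy's continuity theorem.

\begin{lemma}\label{lem:ac}
The measure $m_t$ is carried by $\Omega\times\Sph$ and has a density $m_t(x,\omega)$ there. It satisfies $\int m_t(x,\omega)\,d\omega\le C_g$ and, with $C$ independent of $g$,
\begin{equation}\label{eq:dens}
m_t(x,\omega)\le C\Big(\|g^2\|_{L^1}+\frac{\|(g^2)'\|_{L^1}}{\dist(x,\partial\Omega)}\Big).
\end{equation}
\end{lemma}

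\begin{proof}
The bound on $\gamma_t(x,x)$ shows that the $x$-marginal is at most $C_g\one_\Omega\,dx$. Now fix $\delta>0$ and consider the terms in \eqref{eq:husimi} with $r_i\ge\delta R$. For these,
\begin{equation}\label{eq:small}
\sum_{r_i\ge\delta R}w_i^{d-2}=O(R^{d-3/2})=o(R^{d-1}).
\end{equation}
Lemma \ref{lem:off}, with $U$ a short interval around $1$, shows that the limit has no mass away from $|p|=1$. For large $R$ the number $r_i/2$ is free for all $\omega$. By Lemma \ref{lem:esseen} and an integration by parts,
\[
\int g\big(\tfrac R{2s}(\lambda-1)\big)^2\,d\mu_\omega(\lambda)\le Cw_i^d\big(R^{-1}\|g^2\|_{L^1}+r_i^{-1}\|(g^2)'\|_{L^1}\big)+O(R^{-\infty}).
\]
Inserting this into \eqref{eq:husimi} gives absolute continuity and \eqref{eq:dens}.
\end{proof}

\subsection{The law of reflection}

\begin{proposition}\label{pro:flow}
For every bounded Lipschitz $\Omega$ and every $t\in\R$ we have $m_t=m_0\circ\Phi_{-t}$ almost everywhere.
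\end{proposition}

\begin{proof}
Let $P=\one(|A|\le M)$. By \eqref{eq:G}, the trace norm of $\gamma-P\gamma P$ is at most $CR^{d-1}/M$. Replacing $\gamma$ by $P\gamma P$ therefore changes each $m_t$ by at most $C/M$ in $L^1$, and we may assume that $\gamma=P\gamma P$.

For $y\in\R^d$ put $b_y(p)=e^{-iy\cdot p}-1$, so that $b_y(D)=\tau_y-1$. In the first two steps we prove that for all real $a\in C_c^\infty(\R\times\R^d)$,
\begin{equation}\label{eq:key}
\Big|\int b_y(\omega)\,m_t\,(\partial_t+\omega\cdot\nabla_x)a\;dx\,d\omega\,dt\Big|\le C\iint_{\R\times\partial\Omega}|a|\,|y\cdot\nu|^{s/2}\,d\sigma\,dt .
\end{equation}
The constant is independent of $a$ and locally bounded in $y$. By a partition of unity we may assume that $a$ is supported either away from $\partial\Omega$ or in one Lipschitz chart.

\emph{Step 1. The commutator.} Fix $t$, and write $a_R=a(t,\cdot/R)$ and $B=a_R(\tau_y-1)$. Let $u_j$ and $f_j$ be as in Lemma \ref{lem:local}. The derivative of $\tr(B\gamma_t)$, with $B$ held fixed, is $\frac{iR}{2s}\tr([H,PBP]\gamma_t)$. Since the $f_j$ annihilate $\HH$,
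\begin{equation}\label{eq:comm}
(u_j,[H,PBP]u_l)=(u_j,[H_0,B]u_l)-(f_j,a_R\tau_yu_l)+(\tau_{-y}a_Ru_j,f_l).
\end{equation}
If $a(t,x)=\int\check a(\eta)e^{i\eta\cdot x}\,d\eta$, then
\[
\frac{iR}{2s}[H_0,B]=\int\check a(\eta)\,e^{i\eta\cdot x/R}\,\frac{iR}{2s}\big(|D+\eta/R|^{2s}-|D|^{2s}\big)b_y(D)\,d\eta .
\]
We have $|b_y(p)|\le C\min\{1,|p|\}$, and this factor compensates for the singularity of the symbol at $p=0$. By \eqref{eq:elem} the multiplier under the integral is bounded by $C\langle\eta\rangle^2\langle p\rangle^s$. For fixed $\eta$ it converges to $i\eta\cdot p\,|p|^{2s-2}b_y(p)$, uniformly in $p$ after division by $\langle p\rangle^s$. Thus
\[
\frac{iR}{2s}[H_0,B]-(\nabla_xa)(t,\cdot/R)\cdot D\,|D|^{2s-2}b_y(D)\longrightarrow0
\]
in norm as an operator from $H^s$ to $L^2$. By \eqref{eq:wigner}, the first term in \eqref{eq:comm} contributes $\int b_y\,m_t\,\omega\cdot\nabla_xa\,dx\,d\omega$ to the limit of $R^{1-d}\frac d{dt}\tr(B\gamma_t)$.

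\emph{Step 2. The boundary terms.} If $a$ is supported away from $\partial\Omega$, the other two terms in \eqref{eq:comm} vanish for large $R$. Otherwise we work in a chart where $\Omega=\{x_d>h(x')\}$. Let $\mathbf e$ be the $d$-th unit vector and $h_R=Rh(\cdot/R)$. We take a partition of unity $\sum_k\chi_k=1$ consisting of translates of one function, with $\chi_k$ supported in $B(z_k,1)$.

The function $a_R\tau_y\chi_ku_l$ belongs to $\HH$ unless $z_k$ lies within a bounded distance of both $\partial\Omega_R$ and $\supp a_R$. For the remaining $O(R^{d-1})$ indices $k$ we put
\[
\delta_k=\sup_{|x'-z_k'|\le1}|h_R(x'+y')-h_R(x')-y_d| .
\]
These numbers are bounded. Both $\tau_{\delta_k\mathbf e}\chi_ku_l$ and $\tau_{y+\delta_k\mathbf e}\chi_ku_l$ belong to $\HH$, so
\[
(f_j,a_R\tau_y\chi_ku_l)=\big(f_j,a_R\tau_y(1-\tau_{\delta_k\mathbf e})\chi_ku_l\big).
\]
The function on the right is supported within a bounded distance of $z_k$. There we may insert a further cutoff, and multiplication by $a_R$ has norm at most $C|a_R(z_k)|+O(R^{-1})$ in $H^s$. We apply both parts of Lemma \ref{lem:local} and the Schwarz inequality for Hilbert--Schmidt norms. The result is that the matrix $(f_j,a_R\tau_yu_l)_{j,l}$ has trace norm at most
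\begin{equation}\label{eq:tracenorm}
\frac CR\sum_k\big(|a_R(z_k)|+O(R^{-1})\big)\,\delta_k^{s/2}.
\end{equation}

If $|Rx'-z_k'|\le1$, then
\[
\delta_k\le\delta_R(x'):=\sup_{|z'|\le2}|h_R(Rx'+z'+y')-h_R(Rx'+z')-y_d| .
\]
At each point of differentiability of $h$ we have
\[
\delta_R(x')\longrightarrow|y'\cdot\nabla h(x')-y_d|\le C|y\cdot\nu| .
\]
The balls $|Rx'-z_k'|\le1$ have volume $cR^{1-d}$ and bounded overlap. By Rademacher's theorem and dominated convergence, \eqref{eq:tracenorm} is therefore at most
\[
R^{d-2}\Big(C\int_{\partial\Omega}|a|\,|y\cdot\nu|^{s/2}\,d\sigma+o(1)\Big).
\]
The last term in \eqref{eq:comm} is estimated in the same way, with $-y$ in place of $y$. Since $\|\gamma_t\|\le C$, integration over $t$ proves \eqref{eq:key}.

\emph{Step 3. Transport along chords.} If $a$ is supported in $\R\times\Omega$, then \eqref{eq:key} says that the measure $\big(\int m_t(\partial_t+\omega\cdot\nabla_x)a\,dx\,dt\big)d\omega$ has a constant Fourier transform on $\R^d$. It is carried by the unit sphere, so it vanishes. Hence $m_t(x,\omega)$ is constant along almost every chord traversed at unit speed. Let $\jmath_\pm(t,x,\omega)$ be its value on the chord that starts at $(x,\omega)\in\Sigma_+$, respectively ends at $(x,\omega)\in\Sigma_-$, at time $t$.

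By Lemma \ref{lem:ac}, the mass of $m_t$ within distance $r$ of $\partial\Omega$ is at most $Cr$. A chord of length $L$ spends at least the time $\min\{L,r\}$ there after its start. Dividing by $r$ and letting $r\to0$, we find that $\jmath_+$ is integrable on $\Sigma_+$, locally in time. The same holds for $\jmath_-$. We may therefore integrate along chords in \eqref{eq:key}, and the integral on its left side becomes $\iint a\,Z_y\,d\sigma\,dt$, where
\[
Z_y(t,x)=\int_{\omega\cdot\nu<0}\jmath_-\,b_y\,|\omega\cdot\nu|\,d\omega-\int_{\omega\cdot\nu>0}\jmath_+\,b_y\,|\omega\cdot\nu|\,d\omega .
\]

\emph{Step 4. Reflection.} Since $a$ is arbitrary, $|Z_y(t,x)|\le C|y\cdot\nu(x)|^{s/2}$ for almost every $(t,x)$. This holds simultaneously for all rational $y$, and by continuity for all $y$. Thus $Z_y(t,x)=0$ whenever $y\perp\nu(x)$.

Let $\omega'$ be the tangential part of $\omega$. On each hemisphere $|\omega\cdot\nu|\,d\omega=d\omega'$. We have shown that the integrable function
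\[
\omega'\longmapsto\jmath_-\big(t,x,\omega'-\sqrt{1-|\omega'|^2}\,\nu\big)-\jmath_+\big(t,x,\omega'+\sqrt{1-|\omega'|^2}\,\nu\big)
\]
on the unit ball of the tangent plane has a constant Fourier transform. By the Riemann--Lebesgue lemma it vanishes.

So $m$ is constant across almost every reflection. The billiard map preserves null sets, and almost every trajectory has finitely many reflections in bounded time. Hence, for each $t'$, we have $m_{t+t'}\circ\Phi_{t'}=m_t$ for almost every $t$. By continuity in $L^1$ this holds for all $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:qe}]
Choose arbitrary numbers $0\le\theta_j\le1$, which may depend on $R$. Let $\gamma$ be the dilate of $\sum\theta_j|u_j\rangle\langle u_j|$, the sum being over $R\le\lambda_j^{1/2s}<R+1$. Then $\gamma_t=\gamma$, so every limit $m_0$ is invariant by Proposition \ref{pro:flow}. By ergodicity it is constant. Hence \eqref{eq:wigner} gives
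\[
R^{1-d}\sum\theta_j\big((u_j,a\,b(D/R)u_j)-\langle ab\rangle\big)\longrightarrow0 .
\]
The theorem follows by choosing $\theta_j\in\{0,1\}$ according to the sign of the real or the imaginary part of the $j$-th term.
\end{proof}

\section{Local asymptotics in the bulk}\label{sec:bulk}

We now assume that $\Omega$ is non-periodic. We fix $\delta>0$ and put $\mathcal B=\{i:r_i\ge\delta R\}$. Constants may depend on $\delta$. Functions of $A$ are written as $F(\zeta)=\int\check F(t)e^{-it\zeta}\,dt$. The next lemma is a measurable version of the argument of Duistermaat and Guillemin \cite{DG}.

\begin{lemma}\label{lem:long}
If $\check F\in C_c^\infty(\R\setminus\{0\})$, then $\sum_{i\in\mathcal B}\tr(\varphi_iF(A)\varphi_i)=o(R^{d-1})$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:off} and \eqref{eq:small}, the sum equals $\tr(F(A)\Pi)+o(R^{d-1})$, where
\[
\Pi=\sum_{i\in\mathcal B}\int_{1/2\le|p|\le2}|\psi_{i,p}\rangle\langle\psi_{i,p}|\,\frac{dp}{(2\pi)^d},\qquad0\le\Pi\le1 .
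\]
Let $\epsilon>0$ be small compared with $\delta$. We partition $\Omega\times\Sph$ into finitely many Borel sets $U_k$ of diameter at most $\epsilon$. Then $\Pi=\sum_k\Pi_k$, where $\Pi_k$ collects the terms with $(x_i/R,p/|p|)\in U_k$.

Let $g(\zeta)=g_0(\epsilon\zeta)$, where $g_0$ is real, $g_0(0)=1$ and $\check g_0\in C_c^\infty(-1,1)$. By \eqref{eq:G}, replacing $F$ by $Fg^2$ changes the trace by at most $C\epsilon R^{d-1}$. With $W_k=g(A)\Pi_k^{1/2}$ we have
\begin{equation}\label{eq:split}
\tr\big((Fg^2)(A)\Pi\big)=\int\check F(t)\sum_k\tr\big(e^{-itA}W_kW_k^*\big)\,dt .
\end{equation}

Pass to a subsequence along which each $\gamma=W_kW_k^*$ has semiclassical measures, and let $m^k$ be the density at time $0$. By Lemma \ref{lem:packet}, $g(A)\psi_{i,p}$ is a superposition of packets $\Psi_t$, up to $O(R^{-\infty})$. These packets are supported within distance $3\epsilon R$ of $x_i$, and their Fourier transforms are $O(R^{-\infty})$ in $L^2$ outside $B(p,R^{-1/2})$. Hence $m^k$ is supported in a set of diameter at most $C\epsilon$ inside
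\[
\mathcal K=\{(x,\omega):\ \dist(x,\partial\Omega)\ge\delta/2\}.
\]
Since $\sum_kW_kW_k^*\le g(A)^2$, \eqref{eq:dens} gives $\sum_km^k\le C/\epsilon$.

Let $b$ be a continuous function on phase space that is bounded above and below by positive constants. We expand the trace in the functions $\psi=\psi_{i,p}$ and use
\[
2|(\psi,e^{-itA}W_kW_k^*\psi)|\le b\,\|W_k^*\psi\|^2+b^{-1}\|W_k^*e^{itA}\psi\|^2,
\]
with $b$ evaluated at $(x_i/R,p)$. We pass to the limit by means of \eqref{eq:husimi} and Proposition \ref{pro:flow}, and then take the infimum over $b$. This yields
\[
\limsup R^{1-d}\big|\tr(e^{-itA}W_kW_k^*)\big|\le\int\sqrt{m^k(z)\,m^k(\Phi_{-t}z)}\;dz .
\]
The integrand vanishes unless $z\in\mathcal K$ and $|\Phi_{-t}z-z|\le C\epsilon$. By the Schwarz inequality its sum over $k$ is at most $C/\epsilon$. From \eqref{eq:split} and Fatou's lemma we conclude that
\[
\limsup_{R\to\infty}R^{1-d}|\tr(F(A)\Pi)|\le C\epsilon+C\int_{\mathcal K}\frac1\epsilon\big|\{t\in\supp\check F:\ |\Phi_{-t}z-z|\le C\epsilon\}\big|\,dz .
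\]

A trajectory that comes within $C\epsilon$ of $z\in\mathcal K$ leaves this neighborhood within time $2C\epsilon$. It must hit the boundary before it can return, and this takes at least the time $\delta/4$. So the integrand is bounded uniformly in $\epsilon$. A trajectory is continuous at the times when it is in $\Omega$. By compactness of $\supp\check F$, the integrand therefore vanishes for small $\epsilon$ unless $z$ is periodic. Dominated convergence completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:bulk}]
A dilation by $\lambda^{1/2s}$ moves $\lambda$ to $1$, preserves $\mathcal B$, and changes the constants in \eqref{eq:part} by bounded factors. So it suffices to treat $\lambda=1$. Let
\[
Y_R(\zeta)=R^{1-d}\sum_{i\in\mathcal B}\E_i\big(1+2s\zeta/R\big).
\]
We have to show that $Y_R(0)\to0$.

For $i\in\mathcal B$ and large $R$, the number $\delta R/2$ is free for all $\omega$. By \eqref{eq:EXi}, \eqref{eq:small} and Lemma \ref{lem:esseen}, $Y_R(\zeta)$ is bounded as long as $1+2s\zeta/R\in I$. For all other $\zeta$ we have $|\zeta|\ge cR$ and, by \eqref{eq:heat}, $|Y_R(\zeta)|\le CR\langle\zeta\rangle^{d/2s}$. Every subsequence therefore has a further subsequence that converges in the sense of tempered distributions to a bounded function $Y$. We claim that $Y=0$.

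First let $\check f\in C_c^\infty(\R)$ be supported in $|t|\le s\delta/4$. By \eqref{eq:FT},
\[
\int\Xi_\omega(1+2s\zeta/R)f(\zeta)\,d\zeta=O(R^{-\infty})
\]
for all $i\in\mathcal B$ and all $\omega$. In view of \eqref{eq:EXi} and \eqref{eq:small}, this gives $\int Yf\,d\zeta=0$.

Next let $\check f\in C_c^\infty(\R\setminus\{0\})$ and $F(\zeta)=\int_\zeta^\infty f$. Then $\check F\in C_c^\infty(\R\setminus\{0\})$ and
\[
\int Y_Rf\,d\zeta=R^{1-d}\sum_{i\in\mathcal B}\Big(\tr(\varphi_iF(A)\varphi_i)-\|\varphi_i\|^2\int F\big(\tfrac R{2s}(|p|^{2s}-1)\big)\frac{dp}{(2\pi)^d}\Big).
\]
The first part tends to zero by Lemma \ref{lem:long}. The second does so because $\int F\,d\zeta=0$, which makes the $p$-integral $o(R^{-1})$. These two cases show that $Y=0$.

Finally, $e(x,\cdot)$ is non-decreasing, so $Y_R(\zeta)+C\zeta$ is non-decreasing on $[-1,1]$. Let $f\ge0$ be smooth with integral $1$. If $f$ is supported in $(0,\epsilon)$, then $Y_R(0)\le\int Y_Rf+C\epsilon$. If $f$ is supported in $(-\epsilon,0)$, then $Y_R(0)\ge\int Y_Rf-C\epsilon$. Hence $Y_R(0)\to0$.
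\end{proof}

\section{Discussion of the second term}\label{sec:disc}

\subsection{The constant}

By \cite[Proposition 2]{FG} and the positivity of $L^{(2)}_{s,d}$ we have
\[
0<\kappa_{s,d}<\tfrac14c_{d-1},
\]
and the upper bound is the corresponding coefficient for the Dirichlet Laplacian. In particular, \eqref{eq:ev} shows that on every non-periodic Lipschitz domain the analogue of P\'olya's inequality,
\[
\lambda_j>\big(j/(c_d|\Omega|)\big)^{2s/d},
\]
holds for all but finitely many $j$. Exceptions do occur: for small $s$ the inequality fails for the first eigenvalue of the disk \cite{KLS}.

\subsection{Non-periodic domains}

Let $\Omega$ be a polyhedron, and fix a finite sequence of faces. Unfolding a trajectory along these faces defines an isometry $x\mapsto Ox+z$. If the trajectory of $(x,\omega)$ has this itinerary and closes up after time $T>0$, then
\[
O\omega=\omega,\qquad Ox+z=x+T\omega .
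\]
If $O\ne1$, then $\omega$ lies in a fixed proper subspace. If $O=1$, then $\omega=z/|z|$. There are only countably many itineraries, so the periodic points form a null set. This proves the last assertion of Theorem \ref{thm:main}.

A domain with ergodic billiard flow is also non-periodic. Otherwise almost every trajectory would be closed, and ergodicity would force a single closed trajectory to have full measure. Thus both theorems apply, for instance, to the Bunimovich stadium, whose boundary is not $C^2$. For further classes of non-periodic domains we refer to \cite{SV}.

\end{document}
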